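\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\bF}{\mathbf F}
\DeclareMathOperator{\dv}{div}

\title[Singular minimizers in dimension six]{Singular minimizers in the six-dimensional Bernoulli problem for the $p$-Laplace operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all large $p$, the Alt--Caffarelli--Friedman functional for the $p$-Laplacian has a homogeneous global minimizer in $\R^6$ with a singular free boundary. Thus the codimension seven regularity theorem recently announced for $p=2$ does not extend to all exponents. We also obtain a global minimizer in $\R^6$ whose free boundary is analytic but not flat. The proof combines explicit barriers for a limit problem with a flux inequality that takes the place of a global supersolution.
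\end{abstract}

\maketitle

\section{Introduction and main result}

For $1<p<\infty$, $\lambda_\pm>0$ and a bounded open set $D\subset\R^n$, let
\[
J_{\rm TP}(v,D)=\int_D|\nabla v|^p+(p-1)\lambda_+^p\chi_{\{v>0\}}+(p-1)\lambda_-^p\chi_{\{v<0\}}\,dx .
\]
Replacing $v$ by $v^+$ does not increase the energy. After division by $\lambda_+$, the minimizers with nonnegative boundary values are therefore those of
\[
J(v,D)=\int_D|\nabla v|^p+(p-1)\chi_{\{v>0\}}\,dx .
\]
They are weak solutions of
\begin{equation}\label{FB}
\Delta_pu=0\quad\text{in }\{u>0\},\qquad |\nabla u|=1\quad\text{on }\partial\{u>0\}\cap D .
\end{equation}

The regularity theory of these functionals began with \cite{AC,ACF} for $p=2$ and with \cite{DP1} for general $p$. The points where the two phases meet are now understood. For $p=2$ they are all regular \cite{DSV}. For general $p$, Bayrami and Fotouhi \cite{BF} proved that minimizers are Lipschitz and that flat two-phase points are regular. The flatness assumption was weakened in \cite{BF2} and removed in \cite{B}. Singularities can thus occur only at one-phase points, and the remaining question is in which dimension they first appear.

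Call this dimension $n^*(p)$. For $p=2$, the monotonicity formula of Weiss \cite{W} and the results of \cite{CJK,JS} give $n^*(2)\ge5$. De Silva and Jerison \cite{DJ} found a singular minimizer in $\R^7$, and the recent preprint \cite{O} proves $n^*(2)=7$. Much less is known for other exponents. Petrosyan \cite{P} showed that $n^*(p)\ge n^*(2)$ when $p$ is close to $2$. Danielli and Petrosyan \cite{DP2} excluded singularities in the plane for $p\ge2$. De Rosa, Neumayer and Yu \cite{DNY} did so for all $p$, and proved that the singular set has dimension less than $n-2$. They also announce a singular minimizer in $\R^3$ for a different, uniformly convex, integrand. For the $p$-Laplacian we know of no earlier example in dimension below seven.

We use the following terminology.
\begin{itemize}
\item A \emph{minimizer in $D$} has least energy in the class $u+W^{1,p}_0(D)$. A \emph{global minimizer} is a minimizer in every bounded open set.
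\item A point of the free boundary $F(u)=\partial\{u>0\}\cap D$ is \emph{singular} if $F(u)$ is not a $C^1$ hypersurface near it.
\item Points of $\R^6$ are written $x=(x',z)\in\R^5\times\R$, with $r=|x'|$. A function of $(r,z)$ is called \emph{axially symmetric}.
\end{itemize}

Our aim is to show that $n^*(p)\le6$ for large $p$.

\begin{theorem}[A singular minimizer in $\R^6$]\label{T1}
There is $p_0$ such that for every $p\ge p_0$ there exists an axially symmetric, one-homogeneous, Lipschitz function $U\ge0$ on $\R^6$ with the following properties.
\begin{enumerate}
\item[(i)] $\{U=0\}$ is the double cone $\{\sqrt{p-1}\,r\le w_p|z|\}$, and $w_p\to2\pi/\sqrt5$ as $p\to\infty$.
\item[(ii)] In every bounded open set, $U$ is the unique minimizer of $J$ with its own boundary values.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C1}
For $p\ge p_0$, $n\ge6$ and any $\lambda_\pm>0$, the functional $J_{\rm TP}$ has a global minimizer in $\R^n$ whose singular set is a linear subspace of dimension $n-6$.
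\end{corollary}

Together with \cite{O}, which our proofs do not use, this shows that the critical dimension depends on $p$. For $p=2$, entire classical stable solutions in $\R^6$ are one-dimensional according to \cite{LZ}. This too fails for large $p$.

\begin{theorem}[A smooth nonflat minimizer]\label{T2}
For $p\ge p_0$ there is a global minimizer of $J$ in $\R^6$ that has analytic free boundary and is not a function of one variable.
\end{theorem}

As $p\to\infty$ the zero set of $U$ collapses onto the axis. In suitable variables, \eqref{FB} then converges to a planar problem that a Legendre transform makes linear, as in the classical hodograph method. Its interior equation is the Euler--Lagrange equation of an exponential functional of the type studied by Evans \cite{E}. A limiting parameter was used in a different way for the Alt--Phillips problem in \cite{SY}.

Minimality from below follows by sliding a subsolution, as in \cite{DJ}. A supersolution would have to resolve the point where its zero set leaves the axis, uniformly in $p$. We avoid this by using a monotone vector field $\bF(r,\nabla u)$ with nonnegative divergence, modelled on the entropy pairs of Lax \cite{L}. Its flux through the free boundary is smallest, asymptotically, at the slope of the cone.

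The exponent $p_0$ is not explicit, and we do not know whether six is optimal. The method needs $\frac{w_0}2\tanh\frac{w_0}2>1$, where $w_0=\frac{\pi(n-2)}{2\sqrt{n-1}}$. The left side is about $1.25$ for $n=6$ and $0.97$ for $n=5$.

\section{Basic properties of minimizers}

From now on $n=6$, $p>6$ and $m=p-1$. Functions in $W^{1,p}$ are then continuous, and minimizers exist by the direct method. We use the following known facts.

\begin{proposition}\label{known}
Let $u\ge0$ be a minimizer of $J$.
\begin{enumerate}
\item[(a)] $u$ is $p$-subharmonic, $p$-harmonic where positive, locally Lipschitz and nondegenerate. Locally uniform limits of minimizers are minimizers \cite{DP1,BF}.
\item[(b)] If $x_0\in F(u)$, $\varphi\in C^2$, $\varphi(x_0)=0$ and $\varphi^+\le u$ near $x_0$, then $|\nabla\varphi(x_0)|\le1$ \cite[Lemma 3.1]{BF}.
\item[(c)] If some blow-up at $x_0\in F(u)$ has the form $(x\cdot e)^+$, then $F(u)$ is analytic near $x_0$ and \eqref{FB} holds classically there \cite{DP1}. In dimension two this is the case at every free boundary point \cite{DP2}.
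\end{enumerate}
\end{proposition}

Blow-ups of an axially symmetric minimizer at points with $r>0$ depend on two variables, so they are planar minimizers. By (c), \emph{such a minimizer has analytic free boundary away from the axis}.

We also recall the identity
\begin{equation}\label{lattice}
J(\max(u,v))+J(\min(u,v))=J(u)+J(v).
\end{equation}
It shows that the maximum of two minimizers with the same boundary values is a minimizer. If the domain and the data are axially symmetric, the supremum of all rotations of a minimizer is therefore an axially symmetric minimizer.

\begin{lemma}\label{comp}
Let $u\in C(\overline D)$ be a nonnegative minimizer in $D$.
\begin{enumerate}
\item[(i)] Let $G\subset D$ be open and let $\varphi\in C^2(\overline G)$ satisfy $0<|\nabla\varphi|<1$ and $\Delta_p\varphi\le0$. If $u\le\varphi^+$ on $\partial G$, then $u\le\varphi^+$ in $G$.
\item[(ii)] Let $x_0\in\overline{\{u>0\}}$, and if $x_0\in\partial D$ assume that $u=0$ on $\partial D$ near $x_0$. If $\varphi\in C^2$, $\varphi(x_0)=0$, $\nabla\varphi(x_0)\ne0$ and $u\le\varphi^+$ near $x_0$, then $|\nabla\varphi(x_0)|\ge1$.
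\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\psi=(u-\varphi^+)^+\chi_G$ and $X=|\nabla\varphi|^{p-2}\nabla\varphi$. On $\{\psi>0\}$ the energy density of $u$ exceeds that of $\varphi^+$ by at least $pX\cdot\nabla\psi$, strictly where $\nabla\psi\ne0$. For $\varphi>0$ this is strict convexity. For $\varphi<0$ it follows from $pX\cdot\nabla u\le|\nabla u|^p+m|\nabla\varphi|^p$. Since $\int X\cdot\nabla\psi\ge0$, comparing $u$ with $u-\psi$ gives $\psi=0$.

(ii) Suppose $|\nabla\varphi(x_0)|<1$, and let
\[
\tilde\varphi=(1+\epsilon)\varphi-A\varphi^2+|x-x_0|^2-s .
\]
Choose in this order $\epsilon$ small, $A$ large, $\rho$ small and $0<s<\rho^2$. Then (i) applies to $\tilde\varphi$ in $D\cap B_\rho(x_0)$. Hence $u=0$ near $x_0$, a contradiction.
\end{proof}

\section{The limit problem}

In the rest of the paper $m$ is large and $o(1)$ refers to $m\to\infty$. Constants $c,C$ do not depend on $m$. We put
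\[
\beta=1-\frac4m,\qquad \zeta=\frac z{\sqrt m},\qquad \bH=\{(t,\zeta):t\ge0\},\qquad \varrho=\sqrt{t^2+\zeta^2}.
\]
The symbol $\cE$ denotes any quantity bounded in absolute value by $o(1)+C/(1+mt)$.

\subsection{Profiles}

A \emph{profile} is a $C^2$ function $\kappa$ on a subset of $\bH$ with $mt+\kappa>0$ and $m+\kappa_t>0$. It describes the level sets of an axially symmetric function $u$ through
\begin{equation}\label{R}
u=mt\quad\text{at}\quad r=R(t,\zeta):=\big(\beta(mt+\kappa)\big)^{1/\beta},
\end{equation}
and $u=0$ for $r\le R(0,\zeta)$. A larger profile gives a smaller function. The dilation $u\mapsto u(s\,\cdot)/s$ replaces $mt+\kappa$ by $s^{-\beta}(mt+\kappa)(s\,\cdot)$. For bounded $t$ and $\kappa$ we have, uniformly,
\begin{equation}\label{expand}
R=m^{1+4/m}t+\kappa+4t\log t-4t+o(1).
\end{equation}

In the $(r,z)$ half-plane write $\nabla u=|\nabla u|\nu$, where $\nu=(\cos\phi,-\sin\phi)$, and let $\tau=(\sin\phi,\cos\phi)$. Put $q=R^{4/m}$ and $w=R_\zeta$. Then
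\[
w=q\kappa_\zeta=\sqrt m\tan\phi,\qquad R_t=q(m+\kappa_t),\qquad |\nabla u|=\frac m{R_t\cos\phi},
\]
and consequently
\[
\ell:=\log\big(r^4|\nabla u|^m\big)=\frac m2\log\Big(1+\frac{w^2}m\Big)-m\log\Big(1+\frac{\kappa_t}m\Big).
\]
We have $\Delta_pu=|\nabla u|^m(\partial_\nu\ell-\partial_\tau\phi)$, with $\partial_\nu=\frac{|\nabla u|}m\partial_t-\frac{\sin\phi}{\sqrt m}\partial_\zeta$ and $\partial_\tau=\frac{\cos\phi}{\sqrt m}\partial_\zeta$. Therefore
\begin{equation}\label{Pm}
\Delta_pu=-\frac{\cos\phi}m|\nabla u|^m\,\cP_m\kappa,\qquad
\cP_m\kappa:=\frac{w_\zeta}{1+w^2/m}+w\ell_\zeta-\frac{1+w^2/m}{q(1+\kappa_t/m)}\,\ell_t .
\end{equation}
On $\{t=0\}$ we set $\cB_m\kappa:=\ell-4\log R=m\log|\nabla u|$. The limit operators are
\[
\cP\kappa=\kappa_{tt}-2\kappa_\zeta\kappa_{t\zeta}+(1+\kappa_\zeta^2)\kappa_{\zeta\zeta},\qquad
\cB\kappa=\tfrac12\kappa_\zeta^2-\kappa_t-4\log\kappa .
\]

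\begin{lemma}\label{struct}
Fix $M$, and regard the operators as functions of $(t,\kappa,\nabla\kappa,D^2\kappa)$ on the set
\[
t+|\kappa|+|\nabla\kappa|+|D^2\kappa|\le M,\qquad M(mt+\kappa)\ge1+mt .
\]
Then $\cP_m$ is affine in $D^2\kappa$, and its second order coefficients converge uniformly to those of $\cP$. The difference $\cP_m-\cP$ and its first derivatives in $(\kappa,\nabla\kappa,D^2\kappa)$ are $\cE$. On $\{t=0\}$, $\cB_m\to\cB$ in $C^1$.
\end{lemma}

\begin{proof}
On this set $R$ is comparable to $1+mt$, $q=1+O(\log m/m)$ and $\partial q/\partial\kappa=O(1/m)$. Since $\nabla q=4q^2R^{-1}(1+\kappa_t/m,\ \kappa_\zeta/m)$, formula \eqref{Pm} has the form $A^{ij}\kappa_{ij}+R^{-1}A^0$. The coefficients are smooth functions of $(\nabla\kappa,q,1/m)$, and at $q=1$, $1/m=0$ the $A^{ij}$ are those of $\cP$. All the claims follow.
\end{proof}

\subsection{An explicit family}

Let
\[
\omega=\frac{\sqrt5}4,\qquad w_0=\frac\pi{2\omega}=\frac{2\pi}{\sqrt5},\qquad b=\frac78 .
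\]

\begin{lemma}\label{family}
There are functions $\kappa^\lambda$, $\lambda\ge0$, even in $\zeta$ and continuous on $\bH$, such that
\begin{equation}\label{scale}
\kappa^{s^3\lambda}(st,s\zeta)=s\kappa^\lambda(t,\zeta)-4st\log s\qquad(s>0)
\end{equation}
and the following hold.
\begin{enumerate}
\item[(i)] $\kappa^0$ is smooth on $\bH\setminus\{0\}$, where $\cP\kappa^0=0$ and $\cB\kappa^0=0$. Moreover $\kappa^0(0,\zeta)=w_0|\zeta|$, and $\kappa^0_\zeta\ge c\zeta/\varrho$ for $\zeta\ge0$.
\item[(ii)] For $\lambda>0$, $\kappa^\lambda$ is smooth on $\bH$, $\kappa^\lambda>\kappa^0$, $\cP\kappa^\lambda<0$ and $\cB\kappa^\lambda>0$.
\item[(iii)] Near $\{\varrho=1\}$ the family is smooth in $\lambda\in[0,1]$. On $\{\varrho=1\}$,
\begin{equation}\label{strict}
\kappa^\lambda-\kappa^0\ge c\lambda,\qquad \cP\kappa^\lambda\le-c\lambda,\qquad \cB\kappa^\lambda\ge c\lambda .
\end{equation}
\end{enumerate}
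\end{lemma}

\begin{proof}
Take $\ell$ and $w$ as independent variables, and let $\cK=\cK_0+\lambda\cK_1$, where
\[
\cK_0=\frac2\pi e^{\ell/4}\cos(\omega w),\qquad \cK_1=e^{-\ell/2}\cosh(b\omega w).
\]
Then $\cK_{\ell\ell}+\cK_\ell+\cK_{ww}=-\frac{11}{1024}\lambda\cK_1$. Define
\[
t=\cK_\ell,\qquad \zeta=-\cK_w-wt,\qquad \kappa^\lambda=\cK+\zeta w+t\big(\tfrac12w^2-\ell\big).
\]
Differentiating gives
\[
d\kappa^\lambda=w\,d\zeta+(\tfrac12w^2-\ell)\,dt+\cK_1\,d\lambda
\]
and, at fixed $\lambda$,
\[
dt=\cK_{\ell\ell}\,d\ell+\cK_{\ell w}\,dw,\qquad d\zeta+w\,dt=-\cK_{\ell w}\,d\ell-(\cK_{ww}+\cK_\ell)\,dw .
\]
The Jacobian of $(\ell,w)\mapsto(t,\zeta)$ is thus $j=\cK_{\ell w}^2+\cK_{\ell\ell}(\cK_{\ell\ell}+\frac{11}{1024}\lambda\cK_1)$, which is positive for $|w|\le w_0$. Inverting the last two relations yields
\[
\cP\kappa^\lambda=w_\zeta+w\ell_\zeta-\ell_t=\frac{\cK_{\ell\ell}+\cK_\ell+\cK_{ww}}j=-\frac{11}{1024}\,\frac{\lambda\cK_1}j .
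\]

For $\lambda=0$ we have $t=\frac1{2\pi}e^{\ell/4}\cos\omega w$ and $\zeta/t=4\omega\tan\omega w-w$. The latter has positive derivative, since $4\omega^2>1$. So $\R\times[-w_0,w_0]$ is mapped diffeomorphically onto $\bH\setminus\{0\}$. At $w=\pm w_0$ one finds $\kappa^0=e^{\ell/4}=w_0|\zeta|$. This proves (i).

Let $\lambda>0$ and $|w|<w_0$. Then $t$ increases from $-\infty$ to $\infty$ as a function of $\ell$. At fixed $t\ge0$ we have $\partial\zeta/\partial w=j/\cK_{\ell\ell}>0$. As $w\to\pm w_0$ we have $\ell\to\infty$, and hence $\zeta\to\pm\infty$. So $\kappa^\lambda$ is well defined and smooth on $\bH$.

The shift $\ell\mapsto\ell+4\log s$ gives \eqref{scale}. Smoothness in $\lambda$ up to $\lambda=0$ follows from the inverse function theorem. Since $\partial_\lambda\kappa^\lambda=\cK_1>0$ and $\kappa^\lambda(0,0)=\frac3\pi e^{\ell/4}>0$, we have $\kappa^\lambda>\kappa^0$.

On $\{t=0\}$ put $\theta=\omega|w|$. There $\pi\lambda\cK_1=e^{\ell/4}\cos\theta$ and $\kappa^\lambda=\cK-w\cK_w$. It follows that $e^{\ell/4}-\kappa^\lambda=2\lambda\cK_1E(\theta)$, where
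\begin{equation}\label{E}
E(\theta)=\frac{\pi/2-\theta\sin\theta}{\cos\theta}-\frac32+\frac{b\theta}2\tanh(b\theta).
\end{equation}
In Appendix \ref{appA} we check that $E\ge1/25$ on $[0,\pi/2)$. Since $\cB\kappa^\lambda=4\log(e^{\ell/4}/\kappa^\lambda)$, the remaining claims follow.
\end{proof}

\section{The cone and its barriers}

\begin{lemma}[The cone]\label{cone}
For large $m$ there is a smooth profile $\kappa_m$ on $\bH\setminus\{0\}$, even in $\zeta$, such that $mt+\kappa_m$ is $\beta$-homogeneous, $\cP_m\kappa_m=0$ and $\cB_m\kappa_m=0$. On compact subsets of $\bH\setminus\{0\}$,
\[
\kappa_m\to\kappa^0\ \text{ in }C^1,\qquad D^2\kappa_m-D^2\kappa^0=\cE .
\]
Moreover $\kappa_m\to\kappa^0$ uniformly on bounded sets, and $\partial_\zeta\kappa_m\ge c\zeta$ on $\{\varrho=1,\ \zeta\ge0\}$.
\end{lemma}

\begin{proof}
In polar coordinates $t=\varrho\cos\vartheta$, $\zeta=\varrho\sin\vartheta$, homogeneity means that
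\[
\kappa=\varrho^\beta k(\vartheta)+m(\varrho^\beta-\varrho)\cos\vartheta .
\]
In the limit this becomes $\kappa=\varrho k-4t\log\varrho$. By dilation it suffices to solve the equation on $\{\varrho=1\}$. There, by ellipticity, it reads $k''=f_m(\vartheta,k,k')$.

The functions $\kappa^0+at$, $|a|\le1$, solve $\cP\kappa=0$ and have $\cB\kappa=-a$. They give solutions of the smooth limit equation $k''=f(\vartheta,k,k')$ that are positive at $\vartheta=\pi/2$. In a fixed neighborhood of these solutions, Lemma \ref{struct} gives
\[
|f_m-f|\le o(1)+\frac C{1+m\cos\vartheta}.
\]
The right side tends to zero in $L^1(0,\pi/2)$. By Gronwall's inequality, the solutions of $k''=f_m$ with the same data at $\vartheta=0$ exist on $[0,\pi/2]$ and converge in $C^1$, uniformly in $a$.

The value of $\cB_m$ at $\vartheta=\pi/2$ is continuous in $a$ and tends uniformly to $-a$. So it vanishes for some $a=a_m\to0$. Let $\kappa_m$ be the even extension of this solution. The bound on $D^2\kappa_m$ follows from the equation. In particular the convergence is $C^2$ near $\vartheta=0$, so the last claim follows from Lemma \ref{family}(i).
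\end{proof}

Let $U$ be the function with profile $\kappa_m$. It is Lipschitz, one-homogeneous and nonincreasing in $|z|$, and it solves \eqref{FB} away from the origin. Its zero set is $\{r\le w_p|\zeta|\}$ with $w_p\to w_0$. This proves part (i) of Theorem \ref{T1}.

\begin{lemma}[Barriers]\label{barriers}
There is $\delta_0>0$ such that the following hold for large $m$.
\begin{enumerate}
\item[(i)] There is a profile $\underline\kappa>\kappa_m$ on $\bH$ with $\cP_m\underline\kappa<0$, $\cB_m\underline\kappa>0$, and $\underline\kappa-\kappa_m\le C\varrho^{\beta-3}$ for $\varrho\ge2$.
\item[(ii)] There is a $(\beta-3)$-homogeneous function $\Psi$, with $c\le\Psi\le C$ on $\{\varrho=1\}$, such that $\kappa_m-\lambda\Psi$ is a profile satisfying $\cP_m>0$ and $\cB_m<0$ wherever $0<\lambda\le\delta_0\varrho^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The errors of size $1/(1+mt)$ will be absorbed by a corrector. Let $G(0)=G'(0)=0$ and $G''(t)=1/(1+mt)$, and put $\Upsilon=\varrho^{\beta-3}G(t/\varrho)$. On compact subsets of $\bH\setminus\{0\}$, both $G$ and $\Upsilon$ tend to zero in $C^1$. Since $tG''\le1/m$, we also have there
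\[
D^2\Upsilon=\frac{\varrho^{-4}}{1+mt/\varrho}\,e_t\otimes e_t+o(1).
\]

Let $\psi$ have $C^2$ norm $O(\delta)$ near $\{\varrho=1\}$. Assume either that $\psi\ge0$ and $\delta\le1$, or that $\delta$ is small. Integrate the derivative of $\cP_m$ along the segment from $\kappa_m$ to $\kappa_m+\varrho^{\beta-1}\psi$, and compare with the same integral for $\cP$ starting from $\kappa^0$. Both operators vanish at the initial point. Lemmas \ref{struct} and \ref{cone} therefore give, on $\{\varrho=1\}$ and for any fixed $A$,
\begin{equation}\label{pert}
\begin{aligned}
\cP_m[\kappa_m+\varrho^{\beta-1}\psi\pm A\delta\Upsilon]&=\cP[\kappa^0+\psi]\pm\frac{A\delta}{1+mt}+\delta\,\cE,\\
\cB_m[\kappa_m+\varrho^{\beta-1}\psi\pm A\delta\Upsilon]&=\cB[\kappa^0+\psi]+\delta\,o(1).
\end{aligned}
\end{equation}
The constant $C$ in $\cE$ does not depend on $A$, because $\cP_m$ is affine in the second derivatives and $\Upsilon\to0$ in $C^1$.

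For (ii), let $\psi_0=\partial_\lambda\kappa^\lambda|_{\lambda=0}$. This function is positive and, by \eqref{scale}, homogeneous of degree $-2$. Differentiating \eqref{strict} at $\lambda=0$ shows that, for some $\delta_0>0$ and all $0<\delta\le\delta_0$,
\[
\cP[\kappa^0-\delta\psi_0]\ge c\delta,\qquad \cB[\kappa^0-\delta\psi_0]\le-c\delta\qquad\text{on }\{\varrho=1\}.
\]
Put $\Psi=\varrho^{\beta-1}\psi_0-A\Upsilon$. The dilation that takes $\{\varrho=s\}$ to $\{\varrho=1\}$ turns $\kappa_m-\lambda\Psi$ into $\kappa_m-\lambda s^{-3}\Psi$. So (ii) follows from \eqref{pert} if $A$ is large.

For (i), let $\chi$ be a smooth cutoff equal to $0$ for $\varrho\le1$ and to $1$ for $\varrho\ge2$. Put
\[
\underline\kappa=\chi\big[\kappa_m+\varrho^{\beta-1}(\kappa^1-\kappa^0)-A\Upsilon\big]+(1-\chi)\big[\kappa^1-AG\big].
\]
At $\varrho=s\ge2$, dilation and \eqref{scale} reduce the claims to \eqref{strict} and \eqref{pert}, with $\delta=s^{-3}$ and $\psi=\kappa^\delta-\kappa^0$. On $\{\varrho\le2\}$ we have $\underline\kappa\to\kappa^1$ in $C^1$ and
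\[
\cP_m\underline\kappa\le\cP\kappa^1+o(1)+\frac{C-cA}{1+mt}.
\]
For large $A$, the claims there follow from Lemma \ref{family}(ii).
\end{proof}

\begin{proposition}[Minimality from below]\label{below}
For large $m$, every minimizer $u$ in a bounded open set $D$ with boundary values $U$ satisfies $u\ge U$.
\end{proposition}

\begin{proof}
Let $\underline u$ be the function with profile $\underline\kappa$, and put $\underline u_s=s\,\underline u(\cdot/s)$. Then $\underline u_s=0$ on $D$ for large $s$, and $\underline u_s\to U$ as $s\to0$. Also $\underline u_s<U$ on $\overline{\{\underline u_s>0\}}$.

If the claim fails, there is a first value $s>0$, coming from infinity, at which $\underline u_s\le u$ with equality at a point $x_0\in\overline D\cap\overline{\{\underline u_s>0\}}$. This point is not on $\partial D$, where $u=U$. If $u(x_0)>0$, we contradict $\Delta_p\underline u_s>0$. If $u(x_0)=0$, we contradict Proposition \ref{known}(b), since $|\nabla\underline u_s(x_0)|>1$.
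\end{proof}

\section{Minimality from above}

Let $\cC=\{r<r_0,\ |z|<h\}$. Put $M=\max_{\{r\le r_0\}}U$ and $z_1=\sqrt m\,r_0/w_p$. We call the cylinder \emph{tall} if $h>z_1+2M$. Minimizers in $\cC$ with boundary values $U$ are extended by $U$ to all of $\R^6$.

\begin{proposition}\label{above}
For large $m$, the only minimizer with boundary values $U$ in a tall cylinder is $U$.
\end{proposition}

The proof occupies this section. We suppose that the statement fails along a sequence $m\to\infty$, and reach a contradiction in Subsection \ref{end}.

\subsection{Symmetry and choice of scale}

Let $u\ne U$ be a minimizer in a tall cylinder. Then $u\ge U$ by Proposition \ref{below}, and $u\le M$ in $\cC$. Lemma \ref{comp}(i), applied in $\cC\cap\{z>z_1\}$ with $\varphi=M+\frac12(z_1-z)$, shows that $u$ vanishes near the top of $\cC$. The same holds near the bottom.

Take the supremum of the rotations of $u$, and then its Steiner symmetrization in $z$. The second operation fixes $U$, preserves order and the measure of level sets, and does not increase $\int|\nabla u|^p$; see \cite{K}. So we may assume that $u$ is axially symmetric, even in $z$ and nonincreasing in $|z|$, and still $u\ge U$, $u\ne U$.

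By the pasting lemma \cite[Lemma 7.9]{HKM}, $u$ is $p$-subharmonic in $\R^6$. The maximum principle in the cylinders $\{r<r_1\}$ then shows that
\begin{equation}\label{mono}
u(r,z)\le u(r,0)\le u(r_1,0)\qquad\text{for }r\le r_1 .
\end{equation}

For $r>0$ write $\{u>0\}=\{|\zeta|<Z(r)\}$. Then $Z(r)\ge r/w_p$, with equality for $r\ge r_0$.

We claim that $Z$ is smooth on $(0,r_0)$. The free boundary is an analytic curve in this strip. Near its upper half, $-u_z\ge0$ solves the linearized equation. If $u_z$ vanishes at a point of the curve, then $e_z$ is tangent there, so $\partial_\nu u_z=\partial_z|\nabla u|=0$. By Hopf's lemma $u_z\equiv0$ nearby. A component of the curve is then a full vertical line, which is impossible because $u(r,0)>0$. Thus $u_z<0$ on the upper half of the curve, and the claim follows.

Next define
\[
R_u(t,\zeta)=\min\big\{r:\ (r,\sqrt m\,\zeta)\in\overline{\{u>0\}},\ u(r,\sqrt m\,\zeta)\ge mt\big\},
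\]
and put $\kappa_u=R_u^\beta/\beta-mt$ and $d=\kappa_m-\kappa_u$. The function $d\ge0$ is upper semicontinuous, has bounded support, and is positive at some point with $t>0$.

\begin{lemma}\label{touch}
Suppose that a profile $\bar\kappa$ touches $\kappa_u$ from below at a point $(t_0,\zeta_0)$ where $d>0$. Then $\cP_m\bar\kappa\le0$ there if $t_0>0$, and $\cB_m\bar\kappa\ge0$ there if $t_0=0$.
\end{lemma}

\begin{proof}
Let $\bar u$ have profile $\bar\kappa$, and let $x_0=(R_u(t_0,\zeta_0),\sqrt m\,\zeta_0)$. Suppose that $u(x)>\bar u(x)$ at a point $x$ near $x_0$. For $t$ slightly larger than $\bar u(x)/m$ we would get $\kappa_u(t,\zeta)<\bar\kappa(t,\zeta)$, which is excluded. So $\bar u$ touches $u$ from above at $x_0$.

If $t_0>0$, then $u(x_0)>U(x_0)$. Hence $x_0\in\cC$, $u$ is $p$-harmonic near $x_0$, and $\Delta_p\bar u(x_0)\ge0$. If $t_0=0$, then $x_0\in\overline{\{u>0\}}$ and $U=0$ near $x_0$, so Lemma \ref{comp}(ii) applies.
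\end{proof}

Let $s>0$ be the largest number such that $d\ge\delta_0s^3\Psi$ at some point of $\{\varrho\ge s\}$. It exists by upper semicontinuity. After a dilation, which changes $r_0$ and $h$, we may take $s=1$. By maximality,
\begin{equation}\label{decay}
d\le\delta_0\Psi\le C\varrho^{\beta-3}\qquad\text{for }\varrho>1 .
\end{equation}
Lemmas \ref{barriers}(ii) and \ref{touch} exclude equality in the first inequality. Therefore
\begin{equation}\label{big}
d\ge c\,\delta_0\qquad\text{at some point of }\{\varrho=1\}.
\end{equation}
For $t=0$, \eqref{decay} gives
\begin{equation}\label{far}
Z(r)\le r/w_p+Cr^{-2}\qquad\text{for }r\ge C .
\end{equation}

\subsection{The flux inequality}

By Appendix \ref{appA}, $\frac{w_0}2\tanh\frac{w_0}2>1$. So there is $\gamma\in(0,\frac12)$ with $\gamma w_0\tanh(\gamma w_0)=1$. The function
\[
\Theta(w)=\frac{\cosh(\gamma w)}w\qquad(w>0)
\]
then attains its minimum only at $w_0$. Let $\sigma\in(0,\frac12)$ solve $\sigma(1-\sigma)=\gamma^2$, and put
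\[
\Omega=\sqrt{(\sigma m-1)(1-\sigma)},\qquad P(\phi)=\cosh(\Omega\phi),\qquad Q=\frac{P'}{\sigma m-1}.
\]
Note that $\Omega/\sqrt m\to\gamma$. For a planar vector $\xi=|\xi|\nu$ with $\phi\in[0,\pi]$, that is, with $\xi_z\le0$, define
\[
\bF(r,\xi)=r^{4\sigma}|\xi|^{\sigma m}\big(P(\phi)\nu+Q(\phi)\tau\big).
\]

\begin{lemma}\label{field}
The map $\bF(r,\cdot)$ is $C^1$ and monotone on $\{\xi_z\le0\}$. If $v$ is axially symmetric and $C^2$, with $v_z\le0$ and $\nabla v\ne0$, then the divergence in the $(r,z)$ plane is
\begin{equation}\label{div}
\dv\bF(r,\nabla v)=r^{4\sigma}|\nabla v|^{\sigma m}\Big(\sigma P\,\frac{\Delta_pv}{|\nabla v|^m}+\frac{4\sigma}r\,Q\sin\phi\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $P'+Q=\sigma mQ$ and $Q'-P=-\sigma P$. Since $d\phi=-\tau\cdot d\xi/|\xi|$, it follows that
\[
D_\xi\bF=\sigma r^{4\sigma}|\xi|^{\sigma m-1}\big[P\,(m\,\nu\otimes\nu+\tau\otimes\tau)+mQ\,(\tau\otimes\nu-\nu\otimes\tau)\big].
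\]
The symmetric part is nonnegative, which gives monotonicity. Formula \eqref{div} follows from this expression and $\Delta_pv=|\nabla v|^{m-1}(mv_{\nu\nu}+v_{\tau\tau}+4v_r/r)$.
\end{proof}

In Appendix \ref{appB} we show that $u\in W^{2,2}_{\rm loc}$ in $\cC\cap\{u>0,\ r>0\}$. So \eqref{div} holds for $u$ almost everywhere in the part $z>0$ of this set, both sides being zero a.e.\ on the critical set. Since $Q\sin\phi\ge0$, we obtain $\dv\bF(r,\nabla u)\ge0$ there.

\begin{lemma}\label{boundary}
As $m\to\infty$, $Z(r)\to r/w_0$ locally uniformly on $(0,\infty)$.
\end{lemma}

\begin{proof}
{\bf Step 1: a comparison function.} Fix a large $K$ and let $\delta=C_1K^{-3}$. Let $g$ be a smooth cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $v$ be the function with profile
\[
\kappa_v=\kappa_m-\delta\varrho^\beta g(\varrho/K).
\]
Then $v\ge U$. By the last claim of Lemma \ref{cone}, $v_z\le0$ for $z\ge0$, and the upper free boundary of $v$ is a graph $\zeta=Z_v(r)$. We have $Z_v=r/w_p$ for $r\le K$. If $C_1$ is large, \eqref{decay} gives $\kappa_u>\kappa_v$ for $\varrho\ge2K$. Hence $u>v$ only at points where $(v/m,\zeta)\in\{\varrho\le2K\}$.

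After dilating any point to $\{\varrho=1\}$, we have
\[
|\cP_m\kappa_v|\le C\delta,\quad r^{4\sigma}|\nabla v|^{\sigma m}P\le C,\quad Q\sin\phi\le\frac Cm,\quad R_t\le Cm,\quad \frac1r\le\frac C{1+mt}.
\]
Also $dr\,dz=\sqrt m\,R_t\,dt\,d\zeta$. Use \eqref{Pm} and \eqref{div} and sum over dyadic annuli. This gives
\begin{equation}\label{bulk}
\frac1{\sqrt m}\int_{\{u>v>0,\ z>0\}}|\dv\bF(r,\nabla v)|\,dr\,dz\le CK^{4\sigma+1}\Big(\delta+\frac{\log m}m\Big).
\end{equation}
On the upper free boundary of $v$ we have $|\nabla v|^m=1+O(\delta)$ and $\sqrt m\,\phi=w_0+O(\delta)+o(1)$. With $ds$ denoting arclength, it follows that
\begin{equation}\label{vflux}
\frac1{\sqrt m}\,\bF(r,\nabla v)\cdot\nu\,ds=r^{4\sigma}\big(\Theta(w_0)+O(\delta)+o(1)\big)\,dr .
\end{equation}

{\bf Step 2: comparison of fluxes.} All integrals are over the quadrant $r,z>0$. For $\epsilon>0$ let
\[
\chi=\min\Big\{1,\Big(\frac{u-v}\epsilon-1\Big)^+\Big\}.
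\]
Its support is a compact subset of $\cC\cap\{u>0\}$, so $\nabla u$ is continuous and bounded on it. No flux of $\bF(r,\nabla u)$ crosses the axis, because of the factor $r^{4\sigma}$. None crosses $\{z=0\}$ either, since there $\phi=0$ or $\nabla u=0$ by \eqref{mono}. Thus $\int\bF(r,\nabla u)\cdot\nabla\chi\le0$.

On $\{v>0\}$, monotonicity gives $\bF(r,\nabla u)\cdot\nabla\chi\ge\bF(r,\nabla v)\cdot\nabla\chi$. Integrating the last expression by parts, we find
\begin{equation}\label{kato}
\begin{aligned}
\frac1\epsilon\int_{\{v=0,\ \epsilon<u<2\epsilon\}}&r^{4\sigma}|\nabla u|^{\sigma m+1}P\\
&\le\int_{\{v>0\}}\chi\,\dv\bF(r,\nabla v)+\int_{\partial\{v>0\}}\chi\,\bF(r,\nabla v)\cdot\nu\,ds .
\end{aligned}
\end{equation}

Put $I=\{r\in(0,r_0):Z(r)>Z_v(r)\}$ and $Z^*=\liminf_{r\uparrow r_0}Z(r)$. Then $I\subset(0,CK)$, and on $\partial\{v>0\}$ the function $\chi$ vanishes unless $r\in I$. Two parts of $\partial\{u>0\}$ lie in the interior of $\{v=0\}$.

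The first is the graph of $Z$ over $I$. On it $|\nabla u|=1$, $ds=dr/\sin\phi$ and $Z'=\cot\phi/\sqrt m$.

The second is the possibly empty segment $\{r=r_0,\ Z_v(r_0)<\zeta<Z^*\}$. Along it $u$ is $C^1$ up to the wall \cite{Li}. Lemma \ref{comp}(ii), with $\varphi$ a multiple of $r_0-r$, shows that $|\nabla u|\ge1$ there.

Let $\epsilon\to0$ in \eqref{kato}, and use the coarea formula near compact pieces of these two curves. The lower limit of the left side is at least the integral of $r^{4\sigma}P\,ds$ over both. Put
\[
\Theta_m(\phi)=\frac{P(\phi)}{\sqrt m\sin\phi}\qquad(0<\phi<\pi).
\]
Then $\Theta_m(w/\sqrt m)\to\Theta(w)$ locally uniformly, and $\Theta_m(w/\sqrt m)\ge\cosh(\Omega w/\sqrt m)/w$. In particular $\min\Theta_m\to\Theta(w_0)$. With \eqref{bulk} and \eqref{vflux} we arrive at
\begin{equation}\label{key}
\int_Ir^{4\sigma}\big(\Theta_m(\phi)-\min\Theta_m\big)\,dr+r_0^{4\sigma}\big(Z^*-Z_v(r_0)\big)^+\le CK^{4\sigma-2}+o(1).
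\end{equation}

{\bf Step 3: convergence.} Fix $\eta>0$. Where $|Z'-1/w_0|\ge\eta$, the quantity $\sqrt m\,\phi$ stays away from $w_0$, so $\Theta_m(\phi)\ge\min\Theta_m+c_\eta$. Since also $|Z'|\le\Theta_m(\phi)$, for large $m$ we have
\[
\big(|Z'-1/w_0|-\eta\big)^+\le C_\eta\big(\Theta_m(\phi)-\min\Theta_m\big).
\]

Let $Y=Z-r/w_p\ge0$. Fix $0<r_1<r_2$ with $r_2$ large, and take $K\ge r_2$. On $(0,\min(r_0,r_2))\setminus I$ we have $Y=0$, and hence $Y'=0$. In \eqref{key} let $m\to\infty$, then $K\to\infty$, and then $\eta\to0$. Because $4\sigma<2$, we get
\[
\int_{(r_1,r_2)\cap(0,r_0)}|Y'|\,dr\to0 .
\]
Along those $m$ for which $r_1\le r_0\le r_2$, we also get $Z^*-r_0/w_p\to0$. When $r_0>r_2$, \eqref{far} gives $Y(r_2)\le Cr_2^{-2}$. Finally $Y=0$ for $r\ge r_0$. In all cases
\[
\limsup_{m\to\infty}\ \sup_{[r_1,r_2]}Y\le Cr_2^{-2}.
\]
Letting $r_2\to\infty$ completes the proof.
\end{proof}

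\subsection{Proof of Proposition \ref{above}}\label{end}

We show that $d\to0$ on $\{\varrho=1\}$, in contradiction with \eqref{big}. Fix $K\ge2$ and $s\in(0,\frac12)$. Let $\alpha=1-5/m$, so that $|x-x_0|^\alpha$ is $p$-harmonic in $\R^6\setminus\{x_0\}$. Put $\rho=R_u(2,0)$. By \eqref{expand}, \eqref{decay} and \eqref{mono},
\[
\rho=2m^{1+4/m}+O(1),\qquad u\le2m\quad\text{in }\{r\le\rho\}.
\]

{\bf Step 1: balls in the zero set.} Let $\zeta_0\in[s,K]$, $x_0=(0,\sqrt m\,\zeta_0)$ and $\epsilon=w_0\zeta_0-s$. We claim that $u=0$ in $B_\epsilon(x_0)$ for large $m$, uniformly in $\zeta_0$.

The function $u$ vanishes on the lateral boundary of $T=\{r<\epsilon,\ \zeta>Z(\epsilon)\}$, and $U=0$ in $T$. If $x_1$ lies on the rim of the base of $T$, comparison in $B_m(x_1)\setminus\{x_1\}$ gives $u\le2m(|x-x_1|/m)^\alpha$. So $u\le C_K$ on the base. Apply Lemma \ref{comp}(i) in $T\cap\cC$ with
\[
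\varphi=C_K+\tfrac12\big(\sqrt m\,Z(\epsilon)-z\big).
\]
It shows that $u=0$ in $T$ for $\zeta\ge Z(\epsilon)+2C_K/\sqrt m$. By Lemma \ref{boundary}, $Z(\epsilon)=\zeta_0-s/w_0+o(1)$, and the claim follows.

{\bf Step 2: small values of $t$.} Comparison in $B_\rho(x_0)\setminus B_\epsilon(x_0)$ gives
\[
u\le2m\,\frac{|x-x_0|^\alpha-\epsilon^\alpha}{\rho^\alpha-\epsilon^\alpha}.
\]
Let $0\le t\le1$. Every point of $\overline{\{u>0\}}$ with $u\ge mt$ is then at distance at least $\mathsf r$ from $x_0$, where
\[
\mathsf r=\Big(\frac t2\rho^\alpha+\Big(1-\frac t2\Big)\epsilon^\alpha\Big)^{1/\alpha}=m^{1+4/m}t+\epsilon+5t\log t+O_K(t)+o(1).
\]
Therefore $R_u(t,\zeta)\ge\mathsf r-m(\zeta-\zeta_0)^2/\mathsf r$.

Suppose that $0\le\zeta\le K$ and $\max(t,\zeta)\ge s$, and choose $\zeta_0=\max(\zeta,s)$. Then $m(\zeta-\zeta_0)^2/\mathsf r\le2s$. Comparing with \eqref{expand} gives
\[
\kappa_u(t,\zeta)\ge w_0|\zeta|-C_Kt(1+|\log t|)-3s-o(1),
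\]
and the same holds for negative $\zeta$ by evenness. Recall that $\kappa^0$ is continuous and $\kappa^0(0,\zeta)=w_0|\zeta|$. We obtain
\begin{equation}\label{low}
d\le\mu_K(s)+o(1)\qquad\text{on }\{t=s,\ |\zeta|\le K\}\cup\{t\le s,\ \varrho=1\},
\end{equation}
where $\mu_K(s)\to0$ as $s\to0$. Together with \eqref{decay}, the lower bound on $\kappa_u$ also shows that $d$ is bounded, independently of $m$, on $S=\{t\ge s,\ \varrho\le K\}$.

{\bf Step 3: the interior.} Let $\Lambda$ be the maximum over $S$ of $\kappa^0+st^2-\kappa_u$. It is bounded independently of $m$. Suppose that $\Lambda>s(K^2+1)$ and that it is attained in the interior of $S$. Then $\bar\kappa=\kappa^0+st^2-\Lambda$ touches $\kappa_u$ from below at a point where $d>0$. But $\cP\bar\kappa=2s$, so $\cP_m\bar\kappa=2s+o(1)>0$ on $S$. This contradicts Lemma \ref{touch}.

The values on $\partial S$ are controlled by \eqref{decay} and \eqref{low}. Using \eqref{low} once more for $t\le s$, we conclude that
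\[
\limsup_{m\to\infty}\ \sup_{\{\varrho=1\}}d\le\mu_K(s)+CK^{-2}+s(K^2+1).
\]
Choosing $K$ large and then $s$ small contradicts \eqref{big}. \qed

\section{Singular and smooth global minimizers}

\begin{proof}[Proof of Theorem \ref{T1}]
Part (i) was proved after Lemma \ref{cone}. Every bounded open set $D$ lies in a tall cylinder $\cC$. A minimizer in $\cC$ with boundary values $U$ exists, and it equals $U$ by Proposition \ref{above}. Any $v\in U+W^{1,p}_0(D)$ with $J(v,D)\le J(U,D)$ extends to a minimizer in $\cC$. Hence $v=U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Extend $\lambda_+U$ to $\R^6\times\R^{n-6}$ independently of the last variables. Replace any competitor by its positive part, and apply Theorem \ref{T1} on almost every slice. This proves minimality. The singular set is $\{0\}\times\R^{n-6}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We follow the blow-up construction used for $p=2$ in \cite{DJS}. Let $u_s$ be an axially symmetric minimizer in $B_1$ with boundary values $(U-s)^+$. For $|y|\le s/\operatorname{Lip}U$ these values lie below $U(\cdot+y)$. By \eqref{lattice} and the uniqueness in Theorem \ref{T1}, $u_s\le U(\cdot+y)$ in $B_1$. So $u_s\le U$, and $\rho_s=\operatorname{dist}(0,\{u_s>0\})$ is positive.

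Since $J(u_s,B_1)\le J((U-s)^+,B_1)\le J(U,B_1)$, lower semicontinuity and uniqueness give $u_s\to U$ uniformly as $s\to0$. Hence $\rho_s\to0$.

By Proposition \ref{known}(a), a subsequence of $u_s(\rho_s\,\cdot)/\rho_s$ converges to an axially symmetric global minimizer $u\not\equiv0$, with $u\le U$ and $u=0$ in $B_1$. Thus $u$ vanishes near the whole axis, and its free boundary is analytic. Every hyperplane meets $\{U=0\}$, so $u$ is not a function of one variable.
\end{proof}

\appendix

\section{Proof of the bound for $E$}\label{appA}

Let $f(\theta)=\frac\pi2(1-\cos\theta)-\theta\sin\theta+\frac{\theta^2}4\cos\theta$. Then $f(0)=f(\pi/2)=0$ and
\[
\frac{f'(\theta)}{\sin\theta}=\frac\pi2-1-\frac12\Big(\theta\cot\theta+\frac{\theta^2}2\Big).
\]
The expression in parentheses has derivative $\cot\theta\,(1-\theta\cot\theta)>0$. So $f$ first increases and then decreases, and $f\ge0$ on $[0,\pi/2]$. Equivalently, the first term in \eqref{E} is at least $\frac\pi2-\frac{\theta^2}4$.

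Since $e^{7\pi/8}>15$, we have $\tanh(7\pi/16)>7/8$. By concavity of $\tanh$,
\[
\frac{b\theta}2\tanh(b\theta)\ge\frac b\pi\tanh\Big(\frac{b\pi}2\Big)\theta^2\ge\frac{49}{64\pi}\theta^2\ge0.24\,\theta^2 .
\]
Hence $E\ge\frac\pi2-\frac32-\frac{\pi^2}{400}>\frac1{25}$. Finally $w_0/2>7\pi/16$, so $\frac{w_0}2\tanh\frac{w_0}2>\frac{49\pi}{128}>1$.

\section{Second derivatives away from the axis}\label{appB}

Here $p$ is fixed. Let $u$ be axially symmetric and $p$-harmonic near a solid torus of revolution that avoids the axis. Let $u_\epsilon$ solve $\dv((\epsilon+|\nabla u_\epsilon|^2)^{(p-2)/2}\nabla u_\epsilon)=0$ in the torus, with boundary values $u$. These functions are smooth, axially symmetric by uniqueness, and locally uniformly Lipschitz. They converge to $u$.

In the $(r,z)$ plane they satisfy $a^{ij}\partial_{ij}u_\epsilon=-4\partial_ru_\epsilon/r$, where the eigenvalues of $(a^{ij})$ lie in $[1,p-1]$. In two variables this implies, locally,
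\[
|D^2u_\epsilon|^2\le-C\det D^2u_\epsilon+C .
\]
For a cutoff $\chi$, two integrations by parts give
\[
\Big|\int\chi\det D^2u_\epsilon\Big|\le C\int|D^2\chi|\,|\nabla u_\epsilon|^2 .
\]
So $D^2u_\epsilon$ is locally bounded in $L^2$, and $u\in W^{2,2}_{\rm loc}$.

\end{document}
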